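# On the moduli space of diffeomorphic algebraic surfaces over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A simply connected smooth four-manifold can carry arbitrarily many complex structures of general type lying in different connected components of the moduli space over $\mathbb Z$. No chain of deformations, field automorphisms, reductions modulo primes and liftings joins two of them. By contrast, the surfaces of Catanese and Wajnryb, and the two types of Horikawa surfaces, become deformation equivalent in characteristic 2. We also show that one surface in characteristic $p$ can have arbitrarily many liftings which are homeomorphic but not diffeomorphic.

## 0. Introduction

Friedman and Morgan [FM] asked whether the smooth structure of an algebraic surface determines its deformation type. Manetti [Ma] showed that it does not, by finding arbitrarily many deformation types on one four-manifold with $b_1=0$. Other counterexamples are pairs of complex conjugate surfaces [KK], [Ca1]. The first simply connected ones were the $(a,b,c)$-surfaces of Catanese and Wajnryb [CW]. Recently the homeomorphic pairs of Horikawa surfaces have joined them [AK], [AAK].

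These results concern the moduli space over $\mathbb C$. Surfaces of general type also have a moduli stack over $\mathbb Z$, and we call two surfaces *$\mathbb Z$-equivalent* if they lie in the same connected component of it. A surface is always $\mathbb Z$-equivalent to its conjugates. We shall see that the simply connected counterexamples just mentioned disappear over $\mathbb Z$ as well. One might therefore hope that the question has a positive answer once all characteristics are allowed. Our main result excludes this.

**Theorem A.** *For every $k>0$ there are $k$ simply connected smooth complex projective surfaces with ample canonical bundle which are orientedly diffeomorphic and pairwise not $\mathbb Z$-equivalent.*

The next theorem shows that this conclusion is strictly stronger than inequivalence over $\mathbb C$.

**Theorem B.**

i) *Whenever the complex surfaces with $K^2=2p_g-4$ and given $p_g$ have two deformation types, there is a smooth surface over $\overline{\mathbb F}_2$ with a lifting of each type over the Witt vectors.*

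ii) *The $(a,b,c)$-surfaces with fixed $b\ge2$ and $a+c\ge 3$ are all $\mathbb Z$-equivalent. Arbitrarily many of them, diffeomorphic and of distinct deformation types, are liftings of a single canonical surface over $\overline{\mathbb F}_2$.*

Over $\mathbb C$, deformation equivalent surfaces are diffeomorphic by Ehresmann's theorem. Over $\mathbb Z$ this implication fails too.

**Theorem C.** *For every prime $p$ and every $k>0$ there is a smooth surface over $\overline{\mathbb F}_p$ with ample canonical bundle having $k$ liftings which are simply connected, homeomorphic and pairwise not diffeomorphic.*

So, even for simply connected surfaces, neither of diffeomorphism and $\mathbb Z$-equivalence implies the other.

The proof of Theorem A starts from the strategy of [Ma]. One takes $(\mathbb Z/2)^r$-covers all of whose deformations are Galois (see also [Pa], [FP]), branched along curves through special clusters of points. Three new ingredients are needed.

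- The branch divisors are chosen so that their classes generate the relevant Picard lattice even after any three are removed. This controls all degenerations in characteristic $\ne2$, and replaces the topological arguments of [Ma].
- Their classes modulo 2 are chosen so that the cover is simply connected and still has only Galois deformations.
- The base is a Kummer surface, and the branch curves force one of its elliptic factors to have non-integral $j$-invariant at 2. Hence the whole component has no points in characteristic 2.

The idea of imposing arithmetic conditions through incidences of branch curves is due to Vakil [Va].

Horikawa surfaces in characteristic 2 were classified by Liedtke [Li], and stable degenerations of the two complex types are studied in [RR]. Theorem C uses a known phenomenon, that a power of a line bundle may lift when the bundle does not [BO], [De].

We do not decide whether Manetti's original examples are $\mathbb Z$-equivalent. Nor do we decide whether simply connected minimal surfaces of general type with the same $K^2$, $\chi$ and divisibility of $K$ are always diffeomorphic.

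Section 1 contains generalities. Theorems B and C are proved in Sections 2 and 3. Section 4 prepares the construction of Section 5, which proves Theorem A.

*Notation.* Surfaces are defined over algebraically closed fields. A *canonical surface* is a projective surface with at most rational double points and ample canonical bundle. We identify a minimal surface of general type with its canonical model.

The letter $R$ denotes a complete discrete valuation ring with algebraically closed residue field, which we enlarge when convenient. A family $\mathcal X/R$ has special fibre $X_0$ and geometric generic fibre $X_\eta$. A *lifting* of a surface over $\overline{\mathbb F}_p$ is a flat projective model over a finite extension of $W=W(\overline{\mathbb F}_p)$. Its topology is that of the generic fibre, for an embedding of the fraction field in $\mathbb C$. The tangent sheaf is $\theta$.

## 1. Deformation equivalence over the integers

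**Definition 1.1.** *$\mathbb Z$-equivalence* is the equivalence relation generated by the following one: two canonical surfaces are related if they are geometric fibres of a flat projective family of canonical surfaces over a connected noetherian scheme.

Every specialization in a noetherian scheme is realized by a discrete valuation ring. Consider a property of canonical surfaces that is insensitive to extension of the ground field. It is invariant under $\mathbb Z$-equivalence provided that, in every family over every $R$, it holds for $X_0$ if and only if it holds for $X_\eta$.

We use three standard facts.

(a) After extension of $R$, a projective family of surfaces with rational double points has a simultaneous minimal resolution, which is a smooth proper algebraic space [Ar].

(b) In a smooth proper family over $R$, a $(-1)$-curve of the special fibre deforms and can be contracted in the family [KU, §9].

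(c) In a family of canonical surfaces over $R$, automorphisms of the generic fibre extend to the family, by uniqueness of the relative canonical model.

Let $G=(\mathbb Z/2)^r$ act on a surface $X$. The *branch divisor* of $\sigma\in G-\{0\}$ is the reduced image in $X/G$ of the curves fixed pointwise by $\sigma$.

**Lemma 1.2.** *Let $G$ act faithfully on a family $\mathcal X/R$ of canonical surfaces, with residue characteristic $\neq2$. Then $G$ acts faithfully on both fibres, and the fibres of $\mathcal X/G$ are their quotients. Branch divisors of distinct elements have no common component. The branch divisor of $\sigma$ on $X_\eta/G$ specializes, as a cycle, to its branch divisor on $X_0/G$.*

*Proof.* Since $|G|$ is invertible, taking invariants commutes with base change. At a smooth point of $X_0$ the stabilizer acts diagonally on $R[[x,y]]$, for suitable coordinates. At a general point of a curve it is therefore trivial or generated by $(x,y)\mapsto(-x,y)$. All the assertions follow. ∎

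Our diffeomorphisms come from the following variant of [Ma, Theorem 1.5]; see also [Ca2].

**Lemma 1.3.** *Consider a proper flat family of complex surfaces with at most isolated complete intersection singularities, over a connected base. Its smooth fibres are orientedly diffeomorphic.*

*Proof.* Let $X$ be any fibre. For each singular point choose a Milnor ball and a good representative of the semiuniversal deformation [Lo]. The base of this deformation is a ball, over which the family of boundaries is trivial. Use the trivialization to replace the part of $X$ in the Milnor ball by a smooth fibre. The complement of the discriminant is connected, so the resulting oriented manifold $\widehat X$ is well defined.

A nearby fibre $X'$ is diffeomorphic to $X$ outside the balls. Inside them it is a fibre of the same deformations. Openness of versality gives $\widehat{X'}\cong\widehat X$. Thus $\widehat X$ is locally constant, and it equals $X$ when $X$ is smooth. ∎

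## 2. Horikawa surfaces and bidouble covers in characteristic 2

In this section we prove Theorem B by writing down integral models.

By [Ho], the minimal complex surfaces with $K^2=2p_g-4$ and given $p_g$ form one deformation type, unless $K^2=8(r-1)$ with $r\ge2$. In that case there are two types.

- The first contains the smooth double covers of $\mathbb F_0$ and $\mathbb F_2$ with these invariants whose branch curve has degree 6 on the ruling.
- The second contains the smooth double covers of $\mathbb F_{2r}$ branched along the negative section and a disjoint curve of degree 5 on the ruling.

For even $r$, only the second type is spin.

**Theorem 2.1.** *For every $r\ge2$ there is a smooth projective surface over $\overline{\mathbb F}_2$ with two liftings over $W$, one of each type.*

*Proof.* Put $i=\lfloor r/2\rfloor$ and $j=r-i$. On $\mathbb P^1_W$ let $m_0=x_0^j$ and $m_1=x_1^i$. Consider the $\mathbb P^2$-bundle over $\mathbb P^1_W$ with fibre coordinates $v,y_0,y_1$ of classes $T$, $T-2if$, $T-2jf$, where $f$ is the class of a fibre. The equation
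$$4v=m_0^2y_1-m_1^2y_0$$
defines a $\mathbb P^1$-bundle $P$. Its generic fibre is $\mathbb F_0$ or $\mathbb F_2$. On its special fibre $y_0=m_0^2u$ and $y_1=m_1^2u$, so this fibre is $\mathbb F_{2r}$, with negative section $u=0$.

Let $L=3T-rf$. In the total space of $L$ over the special fibre consider
$$X_0:\quad \zeta^2+m_0m_1uv^2\zeta=uv^5+a_5u^5v+a_6u^6,\tag{2.2}$$
where $a_5,a_6$ are general binary forms of degrees $8r,10r$.

This surface is smooth. Indeed, a singular point satisfies $m_0m_1uv=0$. Over $u=0$ we have $\zeta=0$, and the differential of the equation is $v^5du\neq0$. Where $u=1$, the function $a_5v+a_6$ has arbitrary 1-jet at any given point. So a singularity at a given point of the two-dimensional locus $m_0m_1v=0$ imposes three independent conditions on $(a_5,a_6)$.

Lift $a_5,a_6$ and read (2.2) on $\mathbb F_{2r}$ over $W$. The discriminant is divisible by $u$, so this lifting is of the second type.

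For the other lifting, we first show that $a_5u^5v+a_6u^6$ is the reduction of some $g\in H^0(P,2L)$. The monomial $y_0^{5-b}y_1^bv$ reduces to $x_0^{2j(5-b)}x_1^{2ib}u^5v$. Its coefficient is an arbitrary form of degree at least $10i-2r\geq 2i-1$. As $b$ runs from 0 to 5, every exponent of $x_1$ from $0$ to $8r$ is obtained. The same argument works for $a_6u^6$.

On the charts $x_0\ne0$ and $x_1\ne0$ of $P$ put
$$h_0=\frac{m_1y_0v^2}{m_0},\qquad h_1=\frac{m_0y_1v^2}{m_1}.$$
The equation of $P$ gives
$$h_1-h_0=\frac{4v^3}{m_0m_1},\qquad y_0y_1v^4-h_0^2=\frac{4y_0v^5}{m_0^2},\qquad y_0y_1v^4-h_1^2=-\frac{4y_1v^5}{m_1^2}.$$
Now take the double cover $z^2=y_0y_1v^4+4g$ of the generic fibre, and substitute $z=2\zeta_0+h_0=2\zeta_1+h_1$. We obtain
$$\zeta_0^2+h_0\zeta_0=\frac{y_0v^5}{m_0^2}+g,\qquad \zeta_1^2+h_1\zeta_1=-\frac{y_1v^5}{m_1^2}+g,\qquad \zeta_0-\zeta_1=\frac{2v^3}{m_0m_1}.$$
These equations define a finite flat double cover of $P$, whose special fibre is (2.2). It is therefore smooth over $W$, and its generic fibre is of the first type. ∎

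An *$(a,b,c)$-surface* is a smooth cover $z^2=f$, $w^2=g$ of $Q=\mathbb P^1\times\mathbb P^1$, where $z,w$ have bidegrees $(a,b),(c,b)$. Such a surface is simply connected. Catanese and Wajnryb [CW] prove two facts.

- The $(a,b,c)$- and $(a+1,b,c-1)$-surfaces are diffeomorphic if $a,b,c-1\ge2$.
- The $(a,b,c)$- and $(a+e,b,c-e)$-surfaces are not deformation equivalent if $a,b,c,e$ are positive and even, $c-e\ge4$, $a\ge 2c+1$, $b\ge c+2$ and $a\geq b+2$.

Fix $a>c\ge1$ and $b\ge2$. Over $\overline{\mathbb F}_2$, let $h$ be an equation of bidegree $(c,b)$ for a union of distinct lines. For general $g_0,f_0$ of bidegrees $(2c,2b),(2a,2b)$ consider
$$X_0:\quad u^2+hu=g_0,\qquad v^2=f_0 .$$

**Lemma 2.3.** *$X_0$ has only ordinary double points, and so is a canonical surface.*

*Proof.* The first equation defines a smooth surface $Y$, by the jet count used above. The surface $X_0$ is singular over the zeros of $df_0$ on $Y$. Such a singularity is an ordinary double point if the mixed second derivative of $f_0$ is nonzero.

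Where $h\ne0$, the map $Y\to Q$ is étale, and a worse singularity at a given point imposes three conditions on $f_0$.

Along $h=0$ take local coordinates $x=h$ and $y$. Outside a finite set, $\partial_yg_0\ne0$. Then $x,u$ are coordinates on $Y$, and $\partial y/\partial u=x/\partial_yg_0$. The mixed derivative at $x=0$ is therefore $\partial_yf_0/\partial_yg_0$. A worse singularity requires $\partial_xf_0=\partial_yf_0=0$ on $Q$, which is two conditions at a point of a curve.

At the finitely many remaining points the differential of $Y\to Q$ is nonzero, so $df_0\neq0$ there for general $f_0$. ∎

**Theorem 2.4.** *For $0\le e\le\min(c,a-c)$, the surface $X_0$ has a lifting which is deformation equivalent to an $(a-e,b,c+e)$-surface.*

*Proof.* Let $R=W[t]/(t^2-2)$. Lift $f_0,g_0$ and the linear factors of $h$ to $R$. Write $h=m\beta$, with $m$ of bidegree $(e,0)$. Choose $n$ of bidegree $(a-c-e,0)$ having no common zero with $m$. Since $\deg m^2+\deg n^2\le 2a$, we can write $f_0=m^2f-n^2g$.

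Let $z,w,v$ be fibre coordinates of bidegrees $(a-e,b)$, $(c+e,b)$, $(a,b)$. The equation $mz-nw=tv$ defines a rank two bundle over $Q_R$. In it, let $\mathcal X$ be the zero scheme of
$$q_1=z^2+n^2(\beta w-g_0)-2f,\qquad q_2=w^2+m^2(\beta w-g_0)-2g,\qquad q_3=v^2+tnwv-f_0 .$$
These satisfy $m^2q_1-n^2q_2=2q_3$.

Where $m$ is invertible, $w,v$ are fibre coordinates and $\mathcal X$ is defined by $q_2,q_3$. Where $n$ is invertible, $z,v$ are fibre coordinates and $\mathcal X$ is defined by $q_1,q_3$. In both cases the two quadratic parts have no common nontrivial zero. Hence $\mathcal X\to Q_R$ is finite and flat.

Modulo $t$ we have $w=mu$ and $z=nu$, and the equations become those of $X_0$. On the generic fibre, $z,w$ are coordinates and the equations are $q_1=q_2=0$. This is a canonical surface, because it is a generization of $X_0$. It belongs to the irreducible family $z^2+\phi w=f'$, $w^2+\psi w=g'$, which contains the $(a-e,b,c+e)$-surfaces. ∎

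*Proof of Theorem B.* Part i) is Theorem 2.1. The cases $e=0,1$ of Theorem 2.4 give the first assertion of ii). For the second, take $c=2k+2$, $b=2c+2$, $a=6c$ and $e=0,2,\dots,2k-2$, and apply [CW]. ∎

## 3. Smooth structures on the liftings of a surface

Let $\mathcal S$ be a smooth proper formal family of surfaces over a complete local ring $(T,\mathfrak m)$, with $H^1(\mathcal O_{S_0})=0$. By [AM], the functor $N\mapsto H^2(1+N\otimes\mathcal O_{\mathcal S})$ on nilpotent $T$-algebras is a smooth commutative formal group $\mathfrak B$, compatible with base change. The kernel of $\mathcal O_{\mathcal S}^*\to\mathcal O_{S_0}^*$ is $1+\mathfrak m\mathcal O_{\mathcal S}$, so there is an exact sequence
$$0\to \operatorname{Pic}\mathcal S\to\operatorname{Pic}S_0\xrightarrow{\ q\ }\mathfrak B(\mathfrak m).\tag{3.1}$$

**Lemma 3.2.** *Let $(S_0,H)$ be an ordinary smooth quartic surface over $\overline{\mathbb F}_p$. For $0\le j\le k$, the pair $(S_0,p^kH)$ has a lifting $(\mathcal S_j,L)$ over $W[\zeta_{p^j}]$ on which $c_1(L)$ has divisibility exactly $p^{k-j}$.*

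Such quartics exist. The Hasse invariant of $f=0$ is the coefficient of $(x_0x_1x_2x_3)^{p-1}$ in $f^{p-1}$, and this is a nonzero polynomial in $f$.

*Proof.* The universal deformation ring of $S_0$ is $T=W[[t_1,\dots,t_{20}]]$ [De]. Since $S_0$ is ordinary, $\mathfrak B$ has height one, so $\mathfrak B\cong\widehat{\mathbb G}_m$.

Modulo $(p,\mathfrak m^2)$, the element $q(H)-1$ is the linear form on $H^1(\theta_{S_0})$ given by cup product with $c_1(H)\in H^1(\Omega^1_{S_0})$. This class is nonzero, by the Euler and conormal sequences and the vanishing of $H^1(\mathcal O_{S_0}(-4))$. By Serre duality we may therefore take $t_1=q(H)-1$.

Specialize $q(H)$ to a primitive $p^j$-th root of unity, and the other $t_i$ to 0. By (3.1), $nH$ lifts if and only if $p^j\mid n$. This remains true after finite extensions. In particular the formal lifting is projective, and the lift $L$ of $p^kH$ is divisible by $p^{k-j}$.

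Conversely, suppose that $c_1(L)$ is divisible by $n$. By the Lefschetz $(1,1)$ theorem, $L=nM$ over a finite extension, and $M$ extends to the smooth model. The class $H$ is primitive, since $H^2=4$ and $\operatorname{Pic}S_0$ is an even lattice. Thus $M$ specializes to $(p^k/n)H$, and $n\mid p^{k-j}$. ∎

*Proof of Theorem C.* In the total space of $p^kH$, let $X_0$ be a general surface $z^2+fz=g$. It is smooth by Bertini's theorem, and its canonical class is the pull-back of $p^kH$. The sections $f,g$ lift to $\mathcal S_j$, because the relevant groups $H^1$ vanish. We obtain liftings $X_j$ of $X_0$ with
$$K^2=8p^{2k},\qquad\chi=2p^{2k}+4.$$
Over $\mathbb C$, the surface $X_j$ is a double cover $\pi\colon X_j\to S_j$ branched along a smooth ample curve $B$, and $K_{X_j}=\pi^*L$.

Since $S_j-B$ is affine, $S_j$ is obtained from a neighbourhood of $B$ by attaching handles of index at least 2. Each handle lifts to $X_j$. Hence $X_j$ is simply connected, and $H_2(X_j,B)\to H_2(S_j,B)$ is onto. It follows that $H_2(X_j)\to H_2(S_j)$ is onto. So $\pi^*$ preserves divisibility, and $K_{X_j}$ has divisibility $p^{k-j}$.

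For $0\le j<k$ the intersection forms are indefinite, with the same rank, parity and nonzero signature. These surfaces are therefore homeomorphic [Fr]. A diffeomorphism between two of them would preserve the orientation, and hence $\pm K$ [Wi]. This is impossible. ∎

The ramification used here is the least possible. For $e<p-1$ the following statement is a consequence of a theorem of Raynaud; see [EJ].

**Proposition 3.3.** *Let $X_0$ be a smooth surface of general type with $H^1(\mathcal O_{X_0})=0$. Suppose it has two simply connected liftings over a ring $R$ of absolute ramification index $e$, whose canonical classes have divisibilities $d\ne d'$. Then $d/d'=p^{\pm j}$ with $p^{j-1}(p-1)\le e$.*

*Proof.* Write $K=dM$ on the first lifting. The class $M$ is unique, hence Galois invariant. It descends because the lifting has a section. Apply (3.1) for the second lifting to the reduction $M_0$. The element $q(M_0)$ has order $p^j$ for some $p^j\mid d$. Then $p^jM_0$ lifts, so $d/p^j$ divides $d'$.

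By symmetry it remains to bound $j$. Multiplication by $p$ in $\mathfrak B$ is the sum of $p(x+\cdots)$ and a series in the $p$-th powers of the coordinates. Let $v(x)\geq1$ be the least valuation of a coordinate of a point $x\neq0$. If $(p-1)v(x)>e$, then $v(px)=v(x)+e$, and $x$ has infinite order. Otherwise $v(px)\ge p\,v(x)$. So a point of order $p^j>1$ satisfies $p^{j-1}\le v(p^{j-1}x)\le e/(p-1)$. ∎

## 4. Special clusters on Kummer surfaces

In this section the characteristic is not 2. By a *Kummer surface* we mean the minimal resolution $Z$ of the double cover of $Q$ branched along eight distinct lines $x=x_i$, $y=y_j$, for $1\le i,j\le4$. It is the Kummer surface of $J_1\times J_2$, where $J_1,J_2$ are the elliptic curves branched at the $x_i$ and at the $y_j$.

Let $\varphi_1,\varphi_2\colon Z\to\mathbb P^1$ be the projections, with fibre classes $\Phi_1,\Phi_2$. Let $C_i,C'_j$ be the ramification curves and $N_{ij}$ the exceptional curves. Then
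$$\Phi_1=2C_i+\sum_jN_{ij},\qquad\Phi_2=2C_j'+\sum_iN_{ij},\qquad\Phi_1\cdot\Phi_2=2.$$
These 24 curves generate a lattice $\Lambda_0$ which does not depend on $Z$. Over $\mathbb C$ it is primitive in $H^2(Z,\mathbb Z)$, since by the Shioda–Tate theorem it equals $\operatorname{Pic}Z$ when $J_1$ and $J_2$ are not isogenous.

**Lemma 4.1.** *Let $Z$ be a K3 surface with an isometric embedding $\Lambda_0\to\operatorname{Pic}Z$, under which the 24 classes are represented by effective divisors. Suppose that every curve common to two of these divisors is orthogonal to $\Lambda_0$. Then $Z$ is a Kummer surface, and the embedding is the standard one.*

*Proof.* A curve with negative degree on $\Phi_1$ would lie in all four divisors $2C_i+\sum_jN_{ij}$, contrary to the hypothesis. So $\Phi_1$ is nef, and likewise $\Phi_2$. These classes are primitive and isotropic, so they define base point free pencils. We get a morphism $Z\to Q$ of degree 2, with branch curve of bidegree $(4,4)$.

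The divisor $C_i$ has a component $\Gamma_i$ with $\Gamma_i\cdot\Phi_2=1$. It is a multiple component of a fibre $\varphi_1^{-1}(x_i)$, and the only component not contracted in $Q$. So the line $x=x_i$ is a branch line. The $\Gamma_i$ are distinct, hence so are the $x_i$. The same holds for the other ruling, and thus $Z$ is a Kummer surface.

Finally, $N_{ij}$ is an effective divisor of square $-2$ lying over $(x_i,y_j)$, so it is the exceptional curve. The classes $C_i,C'_j$ are then determined. ∎

Put $H=4\Phi_1+8\Phi_2$. Then $H^2=128$ and $H\cdot i\Phi_i=16$ for $i=1,2$.

**Definition 4.2.** A *special cluster* on $Z$ is a set $\xi$ of 112 distinct points, with four sections of $H$ generating $I_\xi\otimes H$. It has *type $i$* if the map $\mathcal O_Z^4\to I_\xi\otimes H$ factors through $\varphi_i^*\mathcal Q$, for a rank two quotient bundle $\mathcal Q$ of $\mathcal O_{\mathbb P^1}^4$.

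In that case $\xi$ is the zero scheme of a section of $\varphi_i^*\mathcal Q^\vee\otimes H$. Computing $c_2$ gives $\deg\mathcal Q=i$. The next lemma replaces the Brill–Noether argument of [Ma, §2].

**Lemma 4.3.** *In a family of Kummer surfaces with special clusters over $R$, the special fibre has type $i$ if and only if the generic fibre does.*

*Proof.* Suppose that the generic fibre has type $i$. The corresponding map from $\mathbb P^1$ to the Grassmannian extends over the generic point of the special fibre of $\mathbb P^1_R$. This defines a rank two quotient bundle on the special fibre. The four sections factor through it generically, hence everywhere.

Conversely, suppose that the special fibre has type $i$. The kernel $\mathcal E$ of $\mathcal O^4\to I_\xi\otimes H$ is a rank three bundle on the family. On the special fibre it contains
$$\mathcal N_0=\ker(\mathcal O^4\to\varphi_i^*\mathcal Q)=\mathcal O(-d\Phi_i)\oplus\mathcal O(-d'\Phi_i),\qquad d,d'\ge0,\quad d+d'=i.$$
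The quotient is $\mathcal E_0/\mathcal N_0=\mathcal O(i\Phi_i-H)$.

Thus $\mathcal Hom(\mathcal N_0,\mathcal E_0/\mathcal N_0)$ is a sum of pull-backs of line bundles of negative bidegree on $Q$, and its $H^1$ vanishes. So $\mathcal N_0$ extends to a subbundle $\mathcal N\subset\mathcal E$. The quotient $\mathcal O^4/\mathcal N$ has determinant $i\Phi_i$. Its classifying map therefore contracts the fibres of $\varphi_i$, and the quotient comes from $\mathbb P^1$. ∎

**Lemma 4.4.** *On a complex Kummer surface, the special clusters of type $i$ form a variety of pure dimension $d+4i$, where $d$ is independent of $i$ and $Z$.*

*Proof.* The quotient $\mathcal Q$ is determined by the four sections. It varies in a smooth variety of dimension $4+4i$. The remaining datum lies in an open subset of $H^0(\varphi_i^*\mathcal Q^\vee\otimes H)$. This space has dimension $2\chi(H)-16$, because the bundle is a sum of two nef and big line bundles. ∎

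**Example 4.5.** Over $\mathbb C$, take general $u\in H^0(H)$, $v\in H^0(H-i\Phi_i)$ and $s_0,s_1\in H^0(i\Phi_i)$. The base scheme of the net $\langle u,s_0v,s_1v\rangle$ is $\xi=\{u=v=0\}$. It consists of 112 distinct points, which can be taken off any given curve.

Four general members of the net form a special cluster of type $i$. On the blow-up at $\xi$ they are smooth, and have normal crossings with each other and with any given normal crossing divisor disjoint from $\xi$. A general pencil in the net has 128 distinct base points.

## 5. A global construction

Fix $k$ and $\tau\in\{1,2\}^k$. Let $Z$ be the complex Kummer surface with $(x_1,\dots,x_4)=(\infty,0,1,32)$ and general $y_j$. Put
$$\Pi=\{\infty,0,1,2,4,8,16,32\},$$
and choose general $\alpha,\beta\in PGL_2(\mathbb C)$. We call the following curves *marked*.

1. The 24 curves $C_i,C'_j,N_{ij}$.
2. The fibres $x=\alpha(\pi)$ and $y=\beta(\pi)$, for $\pi\in\Pi$.
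3. The inverse images of $T=\{(t,\beta(t))\}$ and of $T_g=\{(\alpha(t),\beta(g(t)))\}$, for $g(t)=t,\ 2t,\ 2-t$.
4. For $l=1,\dots,k$, four general members of a general net of type $\tau_l$, as in 4.5.

Let $S\to Z$ be the blow-up of

- every point lying on at least three marked curves;
- one general point on each marked curve, called its *private point*;
- $N$ further general points.

The strict transforms $B_1,\dots,B_s$ of the marked curves have normal crossings. (Over each of the four points $(x_i,\beta(x_i))$ two marked curves are simply tangent, and the blow-up makes them transversal.) Let $E_p$ be the exceptional curves, and put $\Lambda=\Lambda_0\oplus\bigoplus\mathbb ZE_p$. The lattice $\Lambda$ and the classes $B_i\in\Lambda$ do not depend on $\tau$.

Let $\varepsilon\colon\Lambda\to(\mathbb Z/2)^N$ record the degrees modulo 2 on the last $N$ exceptional curves.

**Lemma 5.1.** *For $N$ large there are $\lambda_1,\dots,\lambda_t\in\Lambda$ such that:*

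i) *the list contains five disjoint blocks, in each of which the differences generate $\Lambda$;*

ii) *the elements $\varepsilon(\lambda_j)$ are nonzero and distinct;*

iii) $\sum B_i+\sum\lambda_j=0$.

*Proof.* The rank $\rho$ of $\Lambda$ is $N$ plus a constant. Take a basis containing the last $N$ exceptional classes, and add combinations of these to the other members. For large $N$ this gives a basis $e_1,\dots,e_\rho$ with nonzero distinct images under $\varepsilon$.

Put $e_0=0$. Take the classes $c_b+e_i$ for $1\le b\le5$ and $0\le i\le\rho$, two more classes $c_6,c_7$, and a last class determined by iii). Choose $\varepsilon(c_1),\dots,\varepsilon(c_7)$ at random. Each of the $O(\rho^2)$ coincidences forbidden by ii) has probability at most $2^{-N}$, so some choice avoids them all. ∎

A *model surface* is the blow-up of any Kummer surface, in any characteristic $\neq2$, at distinct points indexed like those above. All model surfaces occur in one smooth projective family over a scheme of finite type over $\mathbb Z[1/2]$. The elements of $\Lambda$ define line bundles on this family.

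Choose a relatively ample class $A\in\Lambda$ with $A\cdot E_p=1$ for all $p$. For an even integer $m$, let $(D_j)_{j\in I}$ be the list
$$B_1,\dots,B_s,\quad mA+\lambda_1,\dots,mA+\lambda_t .$$
Put
$$G=(\mathbb Z/2)^I\big/\{(\psi(D_j))_{j\in I}:\psi\in\operatorname{Hom}(\Lambda,\mathbb Z/2)\},$$
and let $\sigma_j\in G$ be the image of the $j$-th basis vector. A nonzero $\psi$ is nonzero on some member of each block. Hence *any four of the $\sigma_j$ are linearly independent*.

A character of $G$ is a subset $\chi\subset I$ such that $\sum_{j\in\chi}D_j=2L_\chi$ for some $L_\chi\in\Lambda$. *Every nonempty $\chi$ contains at least three of the classes $mA+\lambda_j$.* Indeed, it cannot contain exactly one or two of them, by 5.1 ii). It cannot consist of classes $B_i$ only, because of the private points.

By Serre vanishing and duality we can therefore fix $m$ so large that, on every model surface, for all $\chi\ne\emptyset$ and all $j$,
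$$H^0(D_j-L_\chi)=H^1(-L_\chi)=H^0(\theta(-L_\chi))=H^1(\theta(-L_\chi))=0.\tag{5.2}$$
We also require that the classes $mA+\lambda_j$ be very ample without higher cohomology, and that
$$P=2K+\sum_jD_j=2K+tmA$$
be ample. Note that $P$ has the same degree on all the $E_p$.

**Lemma 5.3.** *If $G$ acts faithfully on a canonical surface in characteristic $\ne2$, then no point is fixed by four of the $\sigma_j$.*

*Proof.* A stabilizer acts faithfully on the Zariski tangent space, which has dimension at most 3. So the stabilizer has rank at most 3. ∎

**Definition 5.4.** A *marking* of a canonical surface $X$ in characteristic $\neq 2$ is a faithful $G$-action, with a structure of model surface on $X/G$, such that the branch divisor of $\sigma_j$ has class $D_j$ and all other branch divisors are zero.

**Lemma 5.5.** *Let $X$ be marked, with underlying Kummer surface $Z$.*

i) *Each of the $k$ quadruples in item 4 of the list defines a special cluster on $Z$.*

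ii) *The curve $J_1$ is isomorphic to $y^2=x(x-1)(x-32)$.*

*Proof.* i) The images in $Z$ of the four branch divisors are curves of class $H$ through the corresponding set $\xi$. By 5.3 the four divisors have no common point on $X/G$. Thus the linear parts of their equations span the cotangent space at each point of $\xi$. For the same reason the equations have no common zero away from the blown-up points. A common zero at a blown-up point $p\notin\xi$ would make $E_p$ a component of at least three branch divisors, which is impossible.

ii) The images of the divisors in item 2 are distinct fibres, say $x=u_\pi$ and $y=v_\pi$. The images of those in item 3 have class $\Phi_1+\Phi_2$, so they come from curves of bidegree $(1,1)$ on $Q$. Their classes in $\Lambda$ force the same incidences as in the original configuration. Each of these curves contains three points with distinct first and distinct second coordinates, so it is the graph of a projectivity.

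Use $T_{\mathrm{id}}$ to identify $u_\pi$ with $v_\pi$, and normalize $(u_\infty,u_0,u_1)=(\infty,0,1)$. Put $q=u_2$. The projectivity corresponding to $2t$ is $t\mapsto qt$, so $u_{32}=q^5$. The one corresponding to $2-t$ fixes $\infty$ and $1$ and exchanges $0$ with $q$, so $q=2$. Finally, $T$ sends $(x_1,\dots,x_4)$ to $(v_\infty,v_0,v_1,v_{32})$. ∎

A marking has *type $\tau$* if its $l$-th cluster has type $\tau_l$ for every $l$. In the next two propositions, $\mathcal X/R$ is any family of canonical surfaces.

**Proposition 5.6.** *If $X_0$ has a marking of type $\tau$, then so does $X_\eta$.*

*Proof.* Let $\pi\colon X_0\to S_0$ be the quotient map, with ramification divisors $R_j$. By 5.3, the elements $\sigma_j$ whose branch divisors pass through a given point are independent. So $\pi$ is étale locally given by equations $w_j^2=f_j$. Differentiating them gives an exact sequence
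$$0\to\pi^*\Omega^1_{S_0}\to\Omega^1_{X_0}\to\bigoplus_j\mathcal O_{R_j}(-R_j)\to0 .$$
This is [Ma, 3.8], whose proof needs only that 2 is invertible. As in [Ma, 3.9–3.10], applying $\operatorname{Hom}(-,\mathcal O_{X_0})$ gives exact sequences
$$\bigoplus_{j\notin\chi}H^0(\mathcal O_{D_j}(D_j-L_\chi))\to\operatorname{Ext}^1(\Omega^1_{X_0},\mathcal O_{X_0})^\chi\to H^1(\theta_{S_0}(-L_\chi)).$$
By (5.2), $G$ acts trivially on $\operatorname{Ext}^1(\Omega^1_{X_0},\mathcal O_{X_0})$.

Moreover $H^0(\theta_{X_0})\subset H^0(\pi^*\theta_{S_0})=0$, by (5.2) and the absence of vector fields on K3 surfaces [RS]. So $X_0$ has a universal deformation ring, taken over the Witt vectors if the characteristic is positive. The group $G$ acts trivially on its relative cotangent space. Averaging generators shows that $G$ acts trivially on the ring. Hence the action extends to the completion of $\mathcal X$, and so to $\mathcal X$.

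By 1.2, the quotient $\mathcal X/G$ is smooth over $R$ and the branch divisors deform. They generate $\Lambda$, so all classes of $\Lambda$ extend. Contracting the curves $E_p$ gives a family of K3 surfaces, whose generic fibre is a Kummer surface by 4.1. Thus $X_\eta$ is marked, and its type is $\tau$ by 4.3. ∎

**Proposition 5.7.** *If $X_\eta$ has a marking of type $\tau$, then the residue characteristic is not 2, and $X_0$ has a marking of type $\tau$.*

*Proof.* Enlarge $R$ so that the marking is defined over its fraction field.

*Step 1. The residue characteristic is not 2.* Suppose that it is. Then $X_\eta$ has characteristic zero, and by 5.5
$$j(J_1)=\frac{993^3}{4\cdot31^2}\notin R.$$
After an extension, inertia acts unipotently on $H^1(J_1,\mathbb Q_3)$ and $H^1(J_2,\mathbb Q_3)$, and nontrivially on the first. So it acts with infinite image on their tensor product.

This tensor product embeds in $H^2(Z,\mathbb Q_3)$, and hence in $H^2$ of the minimal resolution of $X_\eta$. By fact (a) and smooth proper base change, inertia acts on the latter through a finite group. This is a contradiction.

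*Step 2. The quotient has rational double points.* By fact (c), $G$ acts on $\mathcal X$. Let $\mathcal Y=\mathcal X/G$. Its special fibre $Y_0$ is a principal prime divisor, so every element of $\Lambda$ extends uniquely to a Weil divisor class on $\mathcal Y$.

By 5.3, at most three closures of branch divisors pass through any point of $Y_0$. Some whole block therefore avoids that point, and a block generates $\Lambda$. Hence *every class of $\Lambda$ is Cartier on $\mathcal Y$*.

The eigensheaves of $\mathcal X\to\mathcal Y$ are the reflexive extensions of the $-L_\chi$, so they are invertible. Thus $\mathcal X\to\mathcal Y$ is flat, and $Y_0$ is Gorenstein. As a tame quotient of $X_0$ it has rational singularities, so they are rational double points. The class $P$ is ample on $Y_0$, because its pull-back is $2K_{X_0}$.

*Step 3. The blown-up points stay distinct.* Let $\mathcal S\to\mathcal Y$ be a simultaneous resolution. By fact (b), $\mathcal S$ is obtained by successively blowing up sections in a family $\mathcal Z$ with minimal special fibre. Since $p_g(Z_0)>0$, the canonical class is nef on both fibres. So $Z_\eta$ is the given Kummer surface, and $Z_0$ is a K3 surface.

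Suppose that one centre on $Z_0$ is infinitely near to another. Then some class $E_p-E_{p'}$ is effective on $S_0$. It has degree zero on $P$, so it is contracted in $Y_0$. By Step 2 it must then be orthogonal to $\Lambda$. But $E_p\cdot(E_p-E_{p'})=-1$. So the centres are distinct.

*Step 4. Conclusion.* Pull back to $S_0$ the 24 branch divisors of item 1, and push them forward to $Z_0$. If a curve is common to two of the resulting divisors, then by 1.2 its strict transform is contracted in $Y_0$. Such a curve is orthogonal to $\Lambda_0$.

By 4.1, $Z_0$ is a Kummer surface, so $S_0$ is a model surface. Then $P$ is ample on $S_0$, and $S_0=Y_0$. By 1.2 the surface $X_0$ is marked, and by 4.3 its type is $\tau$. ∎

We return to the complex surface $S$ constructed at the beginning of this section. Choose general curves in the classes $mA+\lambda_j$, and let $D$ be their union with $B=\bigcup B_i$. The classes $L_\chi$ are building data for a $G$-cover $X_\tau\to S$ branched along $D$ [Pa]. The surface $X_\tau$ is smooth, has ample canonical bundle, and carries a marking of type $\tau$.

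**Proposition 5.8.** *The surfaces $X_\tau$ are simply connected and orientedly diffeomorphic to each other.*

*Proof.* The surface $S$ is simply connected. The exceptional curve over the private point of $B_i$ bounds a meridian of $B_i$ in $S-B$. Hence $\pi_1(S-B)=1$.

By [No, Proposition 3.27], the kernel of $\pi_1(S-D)\to\pi_1(S-B)$ is abelian, because $D$ has normal crossings and the added curves are smooth of positive self-intersection. So $\pi_1(S-D)$ is the cokernel of $H_2(S,\mathbb Z)\to\mathbb Z^I$. Since $\Lambda$ is primitive in $H^2(S,\mathbb Z)$, the quotient of this group by the squares of the meridians is $G$. Those squares bound discs in $X_\tau$, so $\pi_1(X_\tau)=1$.

Now keep $Z$ and the marked curves of items 1–3 fixed, and vary the other data. Call a configuration *admissible* if the blown-up points are distinct, $D$ is reduced, and at most four branch divisors pass through any point. This is an open condition. Any four of the $\sigma_j$ are independent, so the cover of an admissible configuration is normal and a local complete intersection.

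Let $U_\tau$ be the family of admissible configurations in which each quadruple consists of smooth members of the net chosen for $X_\tau$. It is irreducible.

Let $U$ be the family of admissible configurations in which each quadruple consists of smooth members of a pencil in $|H|$ with 128 distinct base points, 112 of which are chosen, ordered and blown up. The class $H$ is very ample on the nodal model of $Z$. As in [Ma, Lemma 2.1], the uniform position theorem [ACGH, III.1] shows that $U$ is irreducible.

Taking a general pencil in each net shows that $U_\tau$ meets $U$. So the union of $U$ and all the $U_\tau$ is connected. Locally over it the covers form flat families, and Lemma 1.3 applies. ∎

*Proof of Theorem A.* Let $M_\tau$ be the set of complex canonical surfaces admitting a marking of type $\tau$. By 5.6 and 5.7, this property is invariant under $\mathbb Z$-equivalence. In particular $M_\tau$ is a union of connected components of the complex moduli space.

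Up to finitely many choices, a marked complex surface of type $\tau$ is given by the following data, subject only to open conditions:

- the points $y_j$ and the projectivities $\alpha,\beta$, modulo a change of the coordinate $y$ (see the proof of 5.5);
- $k$ special clusters of types $\tau_1,\dots,\tau_k$, with their sections taken up to scalars;
- a point on each marked curve, and $N$ further points;
- a member of each linear system $|mA+\lambda_j|$.

By 4.4, these data form a variety of pure dimension $d_0+4\sum_l\tau_l$, where $d_0$ is independent of $\tau$. A canonical surface has finitely many automorphisms, hence finitely many markings. Therefore every irreducible component of $M_\tau$ has dimension $d_0+4\sum_l\tau_l$.

It follows that $M_\tau$ and $M_{\tau'}$ are disjoint when $\sum\tau_l\ne\sum\tau'_l$. This sum takes $k+1$ values. By 5.8, the corresponding surfaces $X_\tau$ are simply connected and diffeomorphic, and no two of them are $\mathbb Z$-equivalent. ∎
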